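# The unitary representations of the unitary group of a C\*-algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every unital C\*-algebra $A$, we prove that all continuous unitary representations of the identity component of $U(A)$ are built from tensor powers and determinants. It follows that every irreducible unitary representation of $U(A)$ is norm continuous. We also determine the extreme characters of $U(A)$ for all infinite-dimensional simple $A$, extend the Kirillov–Olshanski theorem to all infinite-dimensional factors, and show that $U(\ell^2)$ has property (T) in the norm topology.

## 1. Results

Let $A$ be a unital C\*-algebra. Write $U(A)$ for its unitary group with the norm topology, $U_0(A)$ for the identity component, and $G(A)$ for the universal cover of $U_0(A)$. The image of $g\in G(A)$ in $U_0(A)$ is $u_g$. A *representation* of a group is a unitary representation with continuous orbit maps, on an arbitrary Hilbert space.

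### Previous work

The problem of classifying the representations of $U(A)$ was raised by Paterson [Pa] and is the aim of the programme of Beltiţă and Neeb [BN1, BN2]. To my knowledge, the strongest earlier results are these.

* Kirillov [Ki] and Olshanski [O] classified all representations of the unitary group of the compact operators. Pickrell [Pi] treated the separable representations of $U(\ell^2)$. See [N].
* Neeb–Seppänen [NS] and Janssens–Neeb [JN] classified the norm-continuous irreducible representations of mapping groups and gauge groups.
* For general $A$, Beltiţă and Neeb constructed Schur–Weyl representations [BN1]. They also studied the representations that extend holomorphically to the unit ball [BN2].
* Enomoto and Izumi [EI] determined the extreme characters for simple AF algebras, certain algebras of tracial rank zero, and II₁ factors. They proposed a formula for all simple $A$ and left the Jiang–Su algebra as the first open case.

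### The main theorem

Let $\bar A$ be the conjugate algebra. Using maximal tensor products, put
$$T_{p,q}(A)=A^{\otimes p}\otimes\bar A^{\otimes q},\qquad \Gamma_{p,q}(a)=a^{\otimes p}\otimes\bar a^{\otimes q}.$$
A representation is *abelian* if its image is commutative. A representation of $G(A)$ or $U_0(A)$ is *standard* if it has the form
$$g\longmapsto\chi(g)\,\sigma(\Gamma_{p,q}(u_g)),$$
where $\sigma$ is a unital \*-representation of $T_{p,q}(A)$ and $\chi$ is an abelian representation commuting with $\sigma$.

The factor $\chi$ is a determinant. Let $A_0\subset A_{sa}$ be the closed real span of the elements $i[a,b]$ with $a,b\in A_{sa}$. The quotient map integrates to the de la Harpe–Skandalis determinant $G(A)\to A_{sa}/A_0$, and the abelian representations are those that factor through it. The dual of $A_{sa}/A_0$ is spanned by the tracial states.

**Theorem A.** *For every unital C\*-algebra $A$, every representation of $G(A)$ or $U_0(A)$ is a direct sum of subrepresentations of standard representations.*

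No separability, nuclearity, smoothness or norm continuity is assumed.

### Consequences

In Theorems B and C, $G$ is either $U_0(A)$ or $U(A)$.

**Theorem B.** *Every factor representation of $G$ has the form $\pi(u)=\gamma(u)\pi_1(u)$. Here $\pi_1$ is a factor subrepresentation of some $\sigma\circ\Gamma_{p,q}$, and $\gamma$ is a factor representation that commutes with $\pi_1$ and is scalar on $U_0(A)$. In particular, $\pi$ is norm continuous.*

If $\pi_1$ is irreducible, $\sigma$ can be chosen irreducible. So for $A$ of type I, every irreducible representation of $U_0(A)$ is, up to a scalar character, contained in a finite tensor product of irreducible representations of $A$ and their conjugates.

A *character* is a normalized continuous positive definite class function.

**Theorem C.** *Suppose $A$ has no nonzero finite-dimensional representation. The extreme characters of $G$ are exactly the functions*
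$$\psi(u)\prod_{i=1}^p\tau_i(u)\prod_{j=1}^q\overline{\tau'_j(u)},$$
*where $p,q\ge0$, the $\tau_i,\tau'_j$ are extreme tracial states of $A$, and $\psi$ is an extreme character of $G/\overline{[G,U_0(A)]}$.*

If this quotient is abelian, then $\psi\in\operatorname{Hom}(G,\mathbb T)$, and this is the formula conjectured in [EI]. The formula therefore holds for $U_0(A)$ for every infinite-dimensional simple $A$. It holds for $U(A)$ whenever that group is connected, in particular for the Jiang–Su algebra. I do not decide whether the quotient is abelian for every simple $A$.

Without traces, the classification is an equivalence of categories. Let $\mathcal S(A)$ be the $c_0$-sum of the fixed point algebras $T_{p,q}(A)^{S_p\times S_q}$, $p,q\geq0$. This algebra goes back to Arveson [A].

**Theorem D.** *Suppose $A$ has no tracial state.*

1. *Composition with $(\Gamma_{p,q})_{p,q}$ is an equivalence from the category of nondegenerate representations of $\mathcal S(A)$ to the category of representations of $U_0(A)$.*
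2. *$U_0(A)$ has property (T), with a finite Kazhdan set.*

For $A=B(\ell^2)$, part 2 answers a question left open by Bekka [Be]; see [Pe, §3.3].

**Theorem E.** *Let $M$ be a von Neumann algebra with no finite type I summand, and give $U(M)$ the σ-strong topology. Every representation of $U(M)$ is a direct sum of subrepresentations of representations $u\mapsto\sigma_1(u)\cdots\sigma_n(u)$, $n\ge0$. Here the $\sigma_l$ are commuting normal unital \*-representations of $M$, each linear or conjugate-linear.*

### Method

Section 3 extends a given representation to an AW\*-algebra, on the same Hilbert space. This supplies projections that $A$ may lack. Sections 4 and 5 find a vector on which a small corner acts through a determinant, and use it to produce a subrepresentation with bounded weights. Section 6 identifies such a subrepresentation by a highest weight argument.

The use of vectors fixed by corners comes from [Ki, O, Pi]. Highest weight arguments over commutative coefficient algebras appear in [NS].

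## 2. Conventions

For a representation $\pi$ of $G(A)$ on $H$ and $h\in A_{sa}$, define the self-adjoint operator $\rho(h)$ by $\pi(\exp ith)=e^{it\rho(h)}$.

We use three standard consequences of the Trotter product and commutator formulas in a Banach–Lie group.

* A closed subgroup $S$ has a closed Lie algebra $\{x:\exp\mathbb Rx\subset S\}$. A closed normal subgroup of $S$ gives an ideal in it.
* The $h$ for which $\rho(h)$ is bounded form a real subspace closed under $i[\cdot,\cdot]$. On it, $\rho$ is linear and preserves brackets.
* For fixed $\eta$, the $h$ with $\eta\in\operatorname{dom}\rho(h)$ form a real subspace. On it, $h\mapsto\rho(h)\eta$ is linear.

Since $G(A)$ is simply connected, continuous local homomorphisms extend to it. In particular, if a closed ideal $I$ *acts trivially*, meaning $\pi(\exp iI_{sa})=\{1\}$, then $\pi$ factors through $G(A/I)$. Subgroups $SU(k)\subset U_0(A)$ lift canonically to $G(A)$.

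An AW\*-algebra is a C\*-algebra in which the right annihilator of each subset is generated by a projection. We use these classical facts [Ka, Br].

* Corners of an AW\*-algebra $E$ are AW\*-algebras. Maximal abelian subalgebras have totally disconnected spectrum, so every unitary is $e^{ih}$ with $\|h\|\le4$.
* There is a decomposition $E=E_d\oplus zE$. Here $z$ is the supremum of orthogonal central projections $z_k$ with $z_kE\cong M_k(C(X_k))$ and $X_k$ totally disconnected.
* The summand $E_d$ is the sum of a continuous and a properly infinite algebra. If nonzero, it contains a unital copy of $R=\bigcup_nM_{2^n}$, by repeated halving.

## 3. Extension to an AW\*-algebra

Fix a representation $\pi$ of $G(A)$ on $H$. For $c\in A$ and $\xi\in H$ set
$$m_\xi(c)=\sup\{\|\pi(\exp ichc^*)\xi-\xi\|:h\in A_{sa},\ \|h\|\le1\}.$$
Then $m_\xi(cx)\le n\,m_\xi(c)$ whenever $\|x\|^2\le n\in\mathbb N$. Also $m_\xi(t1)\to0$ as $t\to0$. A bounded net $(c_\lambda)$ is *null* if $m_\xi(c_\lambda)\to0$ for all $\xi$.

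**Lemma 3.1.** *A bounded sequence of pairwise orthogonal positive elements is null.*

*Proof.* It suffices to show $\pi(\exp ih_n)\xi\to\xi$ for a unit vector $\xi$ and a bounded sequence of pairwise orthogonal self-adjoint elements $h_n$. The $\rho(h_n)$ commute strongly. Regard them as random variables $T_n$ under the spectral measure of $\xi$.

Given $\varepsilon>0$, orthogonality and continuity give $\delta>0$ such that $\mathbb E\cos(\sum t_nT_n)\ge1-\varepsilon$ for all finite sums with $|t_n|\le\delta$. Averaging over the $t_n$ gives
$$\mathbb E\prod_{n=1}^\infty\left|\frac{\sin\delta T_n}{\delta T_n}\right|\ge1-\varepsilon .$$
The product is at most $1$, and it vanishes unless $T_n\to0$. Hence $T_n\to0$ almost surely. ∎

For a directed set $\Lambda$, write $\ell^\infty=\ell^\infty(\Lambda,A)$. The coordinate maps give an equicontinuous family of representations $\pi_\lambda$ of $G(\ell^\infty)$. The $g$ for which $\pi_\lambda(g)$ converges strongly to a unitary therefore form a closed subgroup. Those with limit $1$ form a closed normal subgroup of it.

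Let $\mathcal L\supset\mathcal L_0$ be the complexified Lie algebras of these groups. They are closed self-adjoint subspaces of $\ell^\infty$, with $A\subset\mathcal L$ and $[\mathcal L,\mathcal L_0]\subset\mathcal L_0$. A net $c$ is null exactly when $c\ell^\infty c^*\subset\mathcal L_0$. In particular, positive null nets belong to $\mathcal L_0$, and their square roots are null.

Let $\mathcal B=C^*(\mathcal L)$, and let $\mathcal I$ be the closed ideal of $\mathcal B$ generated by the positive null nets. The next proof uses commutator identities familiar from Herstein's theory of Lie ideals.

**Lemma 3.2.** *We have $\mathcal I\subset\mathcal L_0$. If $a,b\in\mathcal B_{sa}$ and $a-b\in\mathcal I$, then $\pi(\exp ia_\lambda)-\pi(\exp ib_\lambda)\to0$ strongly.*

*Proof.* We claim that if $r\in\mathcal L_0$ is null and $x\in\mathcal L$, then $xr$ is null and belongs to $\mathcal L_0$.

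Put $D=\overline{r\ell^\infty r^*}\subset\mathcal L_0$. For $d\in D_+$,
$$2xd^2=[x,d^2]+[[x,d],d]+2dxd\in\mathcal L_0.$$
Thus $xD$ and $Dx^*$ lie in $\mathcal L_0$. Next,
$$xd^2x^*=[xd,dx^*]+dx^*xd\in\mathcal L_0,\qquad xdr=[xd,r]+rxd\in\mathcal L_0,$$
because $dx^*xd$ and $rxd$ lie in $D$. The first relation shows that $xr$ is null. The second, with $d=(rr^*)^{1/n}$ and $n\to\infty$, gives $xr\in\mathcal L_0$. This proves the claim.

Now let $c$ be positive and null, and let $v,w$ be products of elements of $\mathcal L$. By the claim, $vc^{1/2}$ and $c^{1/2}w$ lie in $\mathcal L_0$. Hence
$$vcw=[vc^{1/2},c^{1/2}w]+c^{1/2}wvc^{1/2}\in\mathcal L_0 .$$
So $\mathcal I\subset\mathcal L_0$. By Trotter's formula, $\exp(-ia)\exp(ib)$ is a limit of products of elements of $\exp i\mathcal I_{sa}$, which gives the last assertion. ∎

**Proposition 3.3.** *Let $\pi$ be nontrivial. There are an AW\*-algebra $E$, a unital \*-homomorphism $A\to E$, and a representation of $G(E)$ on $H$ whose pullback is $\pi$. Moreover, if $z_k$ are orthogonal projections of $E$ with supremum $z$, then the sequence $(z-\sum_{k\le n}z_k)_n$ is null.*

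*Proof.* Consider pairs $(A,\pi)$ with $H$ fixed. A *morphism* of pairs is a unital \*-homomorphism that is compatible with the representations and preserves every $m_\xi$. A pair is *reduced* if no nonzero closed ideal acts trivially. We record four facts.

* The closed sum of all ideals that act trivially again acts trivially. The quotient by it is a morphism to a reduced pair.
* A morphism out of a reduced pair is injective.
* In a reduced pair, $m_\xi(c)=0$ for all $\xi$ implies $c=0$. Apply Lemma 3.2 to the constant net $cc^*$.
* The closed union of a chain of reduced pairs is a reduced pair, and the inclusions are morphisms. Indeed, the functions $m_\xi(t1)$ are common moduli of continuity, so the local representations extend to the closure. A nonzero closed ideal meets some member of the chain.

*Adjoining a projection.* Let $(a_i)$ be an orthogonal family in $A_+$, and write $C^*(a_i)=C_0(X)$. Let $\Lambda$ be the set of compactly supported positive contractions in $C_0(X)$. Direct it by declaring $e\preceq e'$ if $e=e'$ or $e'e=e$. We construct a morphism to a pair containing a projection $p$ such that
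$$pa_i=a_i\ \text{ for all }i,\qquad (p-e)_{e\in\Lambda}\ \text{ is null}. \tag{1}$$

First,
$$m_\xi(e-e^2)\to0,\qquad \sup_{e'\succeq e}m_\xi(e'-e)\to0. \tag{2}$$
Otherwise we could choose witnesses $e_n\preceq e_n'$ recursively with $e_{n+1}e_n'=e_n'$. The elements $e_n-e_n^2$ are then pairwise orthogonal, and so are the $e_n'-e_n$. This contradicts Lemma 3.1.

By (2), the net $\pi(\exp ite)$ is strongly Cauchy for each $t$. So $\mathbf e=(e)_{e\in\Lambda}$ belongs to $\mathcal L$.

Let $w$ be a self-adjoint noncommutative polynomial in one variable with coefficients in $A$. Apply Lemma 3.2 on the directed set of pairs $e\preceq e'$. The nets $(e)$ and $(e')$ belong to the corresponding $\mathcal L$, and their difference is positive and null. Hence
$$\pi(\exp iw(e'))-\pi(\exp iw(e))\to0$$
strongly. It follows that $w(\mathbf e)\in\mathcal L$, so $B=C^*(A,\mathbf e)\subset\mathcal L$.

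By equicontinuity, $\lim_\lambda\pi_\lambda$ is a representation of $G(B)$. By Lemma 3.2 it factors through $G(A')$, where $A'=B/(B\cap\mathcal I)$. Lifting self-adjoint contractions shows that $A\to A'$ is a morphism. By (2), the image $p$ of $\mathbf e$ is a projection. It satisfies $pa_i=a_i$ because $\|ea_i-a_i\|\to0$. Finally, $m_\xi(p-e)\le\sup_{e'\succeq e}m_\xi(e'-e)$. This proves (1), and later morphisms preserve (1).

*Iteration.* Let $\kappa$ be an infinite cardinal at least the density of $H$. In a reduced pair, an orthogonal family of positive elements of norm one has size at most $\kappa$. Indeed, for each $\xi$ in a dense set and each $n$, only finitely many members satisfy $m_\xi>1/n$.

Start from the reduction of $(A,\pi)$ and build a chain of reduced pairs of length $\kappa^+$. At a successor step, treat all orthogonal families of the current algebra one after another, reducing each time. At limits take closed unions. Let $E$ be the union. Every orthogonal family in $E_+$ lies in one member of the chain, so it has a projection $p$ satisfying (1).

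*The AW\*-property.* Suppose $xa_i=0$ for all $i$. Then $px^*=(p-e)x^*$ for all $e\in\Lambda$. So $m_\xi(px^*)=0$ for all $\xi$, and $xp=0$.

Given $S\subset E$, choose a maximal orthogonal family $(a_i)$ of nonzero positive elements in the right annihilator of $S$. Then $Sp=0$. If $Sy=0$, the element $(1-p)yy^*(1-p)$ lies in the annihilator and is orthogonal to every $a_i$, so it vanishes. The annihilator is therefore $pE$.

For an orthogonal sequence of projections, the same observation shows that $p$ is its supremum. The last assertion then follows from (1). ∎

## 4. Fixed vectors and smoothing

Let $E$ be an AW\*-algebra and $\pi$ a representation of $G(E)$ on $H$. For a projection $c$, the group $G(c):=G(cEc)$ maps naturally to $G(E)$. Let $H^c$ be the space of vectors fixed by the commutator subgroup of $G(c)$.

**Lemma 4.1.** *For a unit vector $\xi$, we have $\operatorname{dist}(\xi,H^c)^2\le2m_\xi(2c)^2$.*

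*Proof.* Put $\varepsilon=m_\xi(2c)$, and restrict to the cyclic $G(c)$-subspace generated by $\xi$. The kernel of $G(c)\to U(cEc)$ is central. Let $Z$ be the von Neumann algebra it generates.

The projection $e$ onto $\overline{Z\xi}$ is an abelian projection of central support $1$ in the type I algebra $Z'$. Let $\operatorname{Tr}$ be the extended centre-valued trace on $Z'$ with $\operatorname{Tr}e=1$.

Each $g\in G(c)$ is an element of the kernel times some $\exp ih$ with $\|h\|\le4$. So every $b$ in the weakly closed convex hull of $\{\pi(g)e\pi(g)^*\}$ satisfies
$$0\le b\le1,\qquad\operatorname{Tr}b\le1,\qquad\langle b\xi,\xi\rangle\ge1-\varepsilon^2 .$$
This hull is a closed convex subset of $L^2(Z',\langle\operatorname{Tr}(\cdot)\xi,\xi\rangle)$. Its element $b$ of least norm commutes with $\pi(G(c))$.

The projection $r=1_{(1/2,1]}(b)$ is abelian, since $\operatorname{Tr}b\le1$ and traces of projections are integer-valued. Thus $G(c)$ acts commutatively on the range of $r$. Finally, $1-r\le2(1-b)$. ∎

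For $I\subset\{1,\dots,k\}$, let $SU(I)\subset SU(k)$ be the subgroup acting on the coordinates in $I$.

**Lemma 4.2.** *Let $k\ge5$, let $K=SU(\{3,\dots,k\})$, and let $f$ be a matrix coefficient of a finite-dimensional representation of $K$. Let $X\in\mathfrak{su}(k)$ be supported on the entries $(1,j),(j,1)$ with $j\ge3$. There is a constant $C$ such that*
$$\|d\pi(X)\pi(f)\xi\|\le C\|\xi\|$$
*for every representation $\pi$ of $SU(k)$ and every vector $\xi$ fixed by $SU(\{1,2,3,4\})$. In particular, $\pi(f)\xi\in\operatorname{dom}d\pi(X)$.*

*Proof.* By decomposing $\pi$, we may assume it is finite-dimensional.

Suppose first that $k=5$. Then $\langle\pi(g)\xi,\xi\rangle=\Phi(g_{55})$ for a function $\Phi$ on the closed unit disc with $|\Phi|\le\|\xi\|^2$. Let $c_t$ be the compression of $e^{tX}$ to the last three coordinates. It is a contraction, and $c_t=1+O(t^2)$. For $\zeta=\pi(f)\xi$,
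$$\langle\pi(e^{tX})\zeta,\zeta\rangle=\int_Kf(b)\Psi(c_tbe_5)\,db,\qquad
\Psi(w)=\int_K\overline{f(a)}\,\Phi(\langle w,ae_5\rangle)\,da .$$

We claim that $\Psi$ is Lipschitz on $\{w\in\mathbb C^3:\frac12\le|w|\le1\}$, with constant at most $C_f\|\xi\|^2$. Rotating $w$ amounts to translating the smooth function $f$, so only the radial direction needs attention.

A coordinate of a random unit vector in $\mathbb C^3$ has density proportional to $(1-|z|^2)_+$. The $SU(2)$-biinvariant matrix coefficients of $SU(3)$ are polynomials in that coordinate and its conjugate. Hence
$$\Psi(rbe_5)=\int_{\mathbb C}\Phi(rz)\,P_b(z,\bar z)\,(1-|z|^2)_+\,dz,$$
where the polynomials $P_b$ have uniformly bounded degrees and coefficients. The weight is uniformly Lipschitz and compactly supported. The substitution $z\mapsto z/r$ proves the claim.

It follows that $\|\pi(e^{tX})\zeta-\zeta\|^2\le C^2t^2\|\xi\|^2$ for small $t$, which settles $k=5$.

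For general $k$, expand $\operatorname{Ad}(b^{-1})X$, $b\in K$, in the basis consisting of the elements $Y=e_{1l}-e_{l1}$ and $Y=i(e_{1l}+e_{l1})$, $l\ge3$. This gives
$$d\pi(X)\pi(f)=\sum_Y\pi(f_Y)\,d\pi(Y),$$
with matrix coefficients $f_Y$. If $l\le4$, then $d\pi(Y)\xi=0$.

If $l\ge5$, there is a finite combination $f'$ of irreducible characters of $SU(\{3,4,l\})$, independent of $\pi$, with $\pi(f_Y)=\pi(f_Y)\pi(f')$. A second expansion writes $\pi(f')d\pi(Y)$ as a finite sum of operators $d\pi(Y')\pi(f'')$ of the kind already treated, inside $SU(\{1,2,3,4,l\})$. ∎

## 5. A subrepresentation with bounded weights

In Sections 5 and 6, $E$ is an AW\*-algebra containing $R=\bigcup_nM_{2^n}$ unitally. Let $s\in R$ be a self-adjoint unitary of trace zero. Any two choices of $s$ are conjugate.

**Proposition 5.1.** *Every nonzero representation of $G(E)$ has a nonzero subrepresentation, invariant under the commutant, on which $\rho(s)$ is bounded.*

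*Proof.* **Step 1: an invariant quadratic form.** Let $(e_{ij})$ be matrix units for some $M_k=M_{2^n}\subset R$. Put
$$c=e_{11}+e_{22},\qquad s=\sum_j(-1)^je_{jj}.$$
For $\eta\in H^c$ and $x\in e_{11}E(1-c)$, define
$$N_\eta(x)=\|\rho(x+x^*)\eta\|^2\in[0,\infty],\qquad Q(\eta)=\sum_{j\ge3}N_\eta(e_{1j}).$$

For self-adjoint $h\in e_{11}Ee_{11}$, the element $\exp i(h-e_{21}he_{12})$ is a commutator in $G(c)$, so it fixes $\eta$. It conjugates $x$ to $e^{ih}x$. Therefore $N_\eta(ux)=N_\eta(x)$ for all unitaries $u$ of $e_{11}Ee_{11}$.

The real subspace $\{N_\eta<\infty\}$ is thus a left $e_{11}Ee_{11}$-module. On it, $N_\eta$ is a real quadratic form invariant under multiplication by $i$, so it comes from a complex semi-inner product. Unitaries act isometrically, so $e_{11}Ee_{11}$ acts by a \*-representation.

Suppose $Q(\eta)<\infty$, and take finitely many $y_l\in e_{11}E(1-c)$. Then $y_l=\sum_{j\ge3}(y_le_{j1})e_{1j}$. The matrix $(y_le_{j1})_{l,j}$ has squared norm $\|\sum y_l^*y_l\|$. Hence
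$$\sum_lN_\eta(y_l)\le\Big\|\sum_ly_l^*y_l\Big\|\,Q(\eta). \tag{3}$$
The group $G(1-c)$ preserves $H^c$. Applying (3) to the elements $e_{1j}u_g$, for $g\in G(1-c)$, shows that it preserves $Q$.

In any representation of $SU(2)$, the Casimir identity gives
$$\rho(e_{1j}+e_{j1})^2+\rho(ie_{1j}-ie_{j1})^2\ge2\,|\rho(e_{jj}-e_{11})|.$$
Also $s(1-c)=\sum_{j\ge3}(-1)^j(e_{jj}-e_{11})$ is a sum of commuting terms. So, as quadratic forms on $H^c$,
$$|\rho(s(1-c))|\le Q. \tag{4}$$

The form $Q$ is closed. On the closure of its domain it is given by a positive self-adjoint operator commuting with $G(1-c)$. The spectral subspace of this operator for $[0,n]$ is $G(1-c)$-invariant. By (4), $\|\rho(s(1-c))\|\le n$ on that subspace.

**Step 2: a vector with $Q<\infty$.** The algebra $R$ contains an infinite orthogonal sequence of nonzero projections. By Lemmas 3.1 and 4.1, one of them, $c'$, has $H^{c'}\ne0$.

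Choose $k\ge8$ and matrix units with $e_{11}+\dots+e_{44}\le c'$. Take $0\ne\xi\in H^{c'}$, and choose $f$ as in Lemma 4.2 with $\zeta=\pi(f)\xi\neq0$. Since $K$ commutes with $G(c)$, we have $\zeta\in H^c$. Lemma 4.2 gives $Q(\zeta)<\infty$. Normalize $\zeta$ and fix $n>Q(\zeta)$.

**Step 3: shrinking the corner.** Write $E=M_k\otimes D$. Choose pairwise orthogonal projections $d_m\in D\cap R$, each the first diagonal element of a system of matrix units $(\epsilon_{ab})$ for a unital matrix subalgebra of $D\cap R$.

Apply Step 1 to the matrix units $e_{ij}\otimes\epsilon_{ab}$, ordered with the index from $M_k$ varying fastest. The element $s$ is unchanged, and $c$ is replaced by $c_m=c\otimes d_m$. Let $Q_m$ be the resulting form and $W_m$ its spectral subspace for $[0,n]$.

We have $\zeta\in H^{c_m}$. In $Q_m(\zeta)$, the terms $e_{1j}\otimes\epsilon_{1b}$ with $j\le2$ contribute zero, because $\zeta\in H^c$. The remaining terms $y$ satisfy $\sum y^*y=1-c$. So (3) gives
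$$Q_m(\zeta)\le Q(\zeta).$$
The projection $\zeta_m$ of $\zeta$ onto $W_m$ therefore satisfies $\|\zeta-\zeta_m\|^2\le Q(\zeta)/n<1$. Any weak cluster point $\zeta_\infty$ of $(\zeta_m)$ is nonzero.

Let $g=\exp ih_1\cdots\exp ih_r\in G(E)$. Define $g_m$ by replacing each $h_j$ with $(1-c_m)h_j(1-c_m)$, and put $s_m=s(1-c_m)$. If $\phi\in C_0(\mathbb R)$ vanishes on $[-n,n]$, then
$$\phi(\rho(s_m))\,\pi(g_m)\,\zeta_m=0 .$$

The sequence $(c_m)$ is null by Lemma 3.1. Lemma 3.2 gives $\pi(g_m)\to\pi(g)$ and $e^{it\rho(s_m)}\to e^{it\rho(s)}$ strongly. Hence $\phi(\rho(s_m))\pi(g_m)\to\phi(\rho(s))\pi(g)$ in the strong\* topology, and so
$$\phi(\rho(s))\,\pi(g)\,\zeta_\infty=0 .$$
Thus the largest subrepresentation on which $\|\rho(s)\|\le n$ contains $\zeta_\infty$. It is invariant under the commutant. ∎

## 6. Highest weights

**Proposition 6.1.** *Let $G'$ be a topological group, and let $\pi$ be a nonzero representation of $G(E)\times G'$ with $\rho(s)$ bounded. Some nonzero subrepresentation of $\pi$ embeds in a representation $\pi'$ such that:*

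* *$G(E)$ acts by a standard representation $\chi\cdot(\sigma\circ\Gamma_{p,q})$;*
* *$G'$ commutes with $\chi$ and $\sigma$, and acts by a multiple of a subrepresentation of $\pi|_{G'}$.*

*Proof.* **Step 1: weights.** Put $t=\|\rho(s)\|$. Choose a power of two $k>2t+8$, and write $E=M_k\otimes D$.

A weight of $SU(k)$ is an element $\nu\in\mathbb Z^k$ modulo constants. Normalize it to have median zero. Then $|\nu|=\sum_i|\nu_i|$ is the largest value of $\nu$ on a diagonal self-adjoint unitary of trace zero. The maximum of $|\nu|$ over the weights of $\pi$ is therefore $t$. Write $H_\nu$ for the weight spaces.

The same holds for a finer matrix algebra $M_k\otimes M_r$ with $r\ge t$. Take a weight of size $t$ there. Permute its positive entries into the first block of size $r$ and its negative entries into the last block. Restricting to $SU(k)$ shows that
$$\lambda=(p,0,\dots,0,-q)$$
is a weight for some $p,q\ge0$ with $p+q=t$. Put $W=H_\lambda$.

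For $u\in U(D)$ and $i\ne j$, the element $e_{ij}\otimes u+e_{ji}\otimes u^*$ is conjugate to $e_{ii}-e_{jj}$, so its generator is bounded. Hence $\rho$ defines a \*-preserving representation, by bounded operators, of the complex Lie algebra
$$\mathfrak s=\mathfrak n_-\oplus\mathfrak h\oplus\mathfrak n_+ .$$
Here $\mathfrak n_+$ and $\mathfrak n_-$ are the strictly upper and lower triangular matrices over $D$. The diagonal part $\mathfrak h$ is spanned by the elements $e_{ii}\otimes ab-e_{jj}\otimes ba$, $i\neq j$.

Write $X_{ij}(a)=\rho(e_{ij}\otimes a)$. This operator shifts weights by $\epsilon_i-\epsilon_j$. By maximality of $t$,
$$X_{ij}(a)H_\nu=0\qquad\text{if }|\nu|=t\text{ and }\nu_i\ge0\ge\nu_j. \tag{5}$$
In particular, $\rho(\mathfrak n_+)W=0$.

Let $\pi_i$ be the representation of $G(D)$ in the $i$-th diagonal position. The group $L=G(D)^k\times G'$ preserves each $H_\nu$. Suppose $|\nu|=t$ and $\nu_i=\nu_j=0$ with $i\ne j$. Taking commutators in (5) gives $\rho(e_{ii}\otimes ab-e_{jj}\otimes ba)=0$ on $H_\nu$. Thus
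$$\pi_i=\pi_j\quad\text{and}\quad\rho(e_{ii}\otimes[a,b])=0\qquad\text{on }H_\nu. \tag{6}$$

**Step 2: associative representations.** Choose disjoint sets $I_+,I_-\subset\{2,\dots,k-1\}$ of sizes $p,q$, and one further index $o$ in this range. Put $\mu=1_{I_+}-1_{I_-}$ and $V=H_\mu$. On $V$, define
$$\chi_0=\pi_o,\qquad
\sigma_l(a)=\begin{cases}\rho((e_{ll}-e_{oo})\otimes a),&l\in I_+,\\ \rho((e_{oo}-e_{ll})\otimes a^*),&l\in I_- .\end{cases}$$
By (6), $\chi_0=\pi_1$ on $V$. So $\chi_0$ is abelian and commutes with every $\sigma_l$. Also by (6), distinct $\sigma_l$ commute. Each $\sigma_l$ is unital and \*-preserving.

Each $\sigma_l$ is also multiplicative. For $l\in I_+$, (5) and (6) give
$$X_{lo}(a)X_{ol}(b)=\sigma_l(ab)\ \text{ on }V,\qquad X_{ol}(1)X_{lo}(1)=1\ \text{ on }H_{\mu-\epsilon_l+\epsilon_o}.$$
Therefore, on $V$,
$$\sigma_l(a)\sigma_l(b)=X_{lo}(a)X_{ol}(1)X_{lo}(1)X_{ol}(b)=\sigma_l(ab).$$
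For $l\in I_-$, argue in the same way from $X_{ol}(a^*)X_{lo}(b^*)=\sigma_l(ab)$.

Exponentiating gives, on $V$,
$$\pi_l(g)=\chi_0(g)\sigma_l(u_g)\qquad(l\in I_+\cup I_-). \tag{7}$$

Consider the map
$$J=\prod_{l\in I_+}X_{l1}(1)\prod_{l\in I_-}X_{kl}(1):W\to V.$$
Every nonzero vector of $W$ is a highest weight vector of weight $\lambda$ for $SU(k)$. So $J$ is a multiple of an isometry. The multiple is nonzero, as one sees in $S^p\mathbb C^k\otimes S^q\overline{\mathbb C^k}$. Rescale $J$ to be isometric.

The map $J$ commutes with $G'$, with $\pi_o$, with $\pi_1\prod_{l\in I_+}\pi_l$, and with $\pi_k\prod_{l\in I_-}\pi_l$. By (6) and (7),
$$J\pi_i(g)=\begin{cases}\chi_0(g)\prod_{l\in I_+}\sigma_l(u_g)\,J,&i=1,\\ \chi_0(g)\,J,&1<i<k,\\ \chi_0(g)\prod_{l\in I_-}\sigma_l(u_g)\,J,&i=k.\end{cases} \tag{8}$$

**Step 3: the standard representation.** Let
$$H'=(\mathbb C^k)^{\otimes I_+}\otimes(\overline{\mathbb C^k})^{\otimes I_-}\otimes V .$$
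For each $l$, let $x\otimes a\in M_k\otimes D$ act by $x$ or $\bar x$ in the $l$-th position and by $\sigma_l(a)$ on $V$. These commuting actions define a representation $\sigma$ of $T_{p,q}(E)$.

Put $\chi(\exp ih)=1\otimes\chi_0(\exp i\sum_jh_{jj})$. This defines an abelian representation of $G(E)$, since $h\mapsto\sum_jh_{jj}$ maps commutators to sums of commutators. Let $G'$ act on $V$. We obtain a representation $\pi'$ of the required form. Write $\rho'$ for its generators.

By (8), the isometry $J'w=e_1^{\otimes p}\otimes\bar e_k^{\otimes q}\otimes Jw$ intertwines $L$, and hence $\mathfrak h$. Its range is annihilated by $\rho'(\mathfrak n_+)$. The Poincaré–Birkhoff–Witt theorem gives
$$\mathcal U(\mathfrak s)=\mathcal U(\mathfrak h)\oplus\big(\mathfrak n_-\mathcal U(\mathfrak s)+\mathcal U(\mathfrak s)\mathfrak n_+\big).$$
It follows that $\langle\rho(y)w,w'\rangle=\langle\rho'(y)J'w,J'w'\rangle$ for all $y\in\mathcal U(\mathfrak s)$ and $w,w'\in W$.

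So $\rho(y)w\mapsto\rho'(y)J'w$ extends to an isometry on $\overline{\rho(\mathcal U(\mathfrak s))W}$. This subspace is invariant under $L$ and $\mathfrak s$, and the isometry intertwines both. Since $\mathfrak s$ and the diagonal matrices span $E$, Trotter's formula gives invariance and intertwining for all of $G(E)\times G'$. ∎

## 7. Proof of Theorem A

It suffices to treat $G(A)$. Indeed, the kernel of $G(A)\to U_0(A)$ acts in a standard representation through $\chi$, so its fixed subspace is again standard.

Pullbacks of standard representations are standard. We may therefore replace $A$ by the algebra $E$ of Proposition 3.3. By Zorn's lemma and polar decomposition of intertwiners, it suffices to show that each nonzero subrepresentation contains a nonzero one that embeds in a direct sum of standard representations. We pass to nonzero subrepresentations freely.

**Step 1: the tail.** Use the decomposition of Section 2, and put $z_{>n}=z-\sum_{k\le n}z_k$. By Proposition 3.3 and Lemma 4.1, $H^{z_{>n}}\ne0$ for some $n$. This subspace is invariant, and we restrict to it. Write
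$$E=E_d\oplus E_f\oplus z_{>n}E,\qquad E_f=\bigoplus_{k\le n}M_k(C(X_k)).$$
Correspondingly $G(E)=G_d\times G_f\times G_t$, and $G_t$ now acts by an abelian representation.

**Step 2: a degree bound on $E_f$.** Finite clopen partitions of the $X_k$ give a directed family of finite-dimensional subalgebras $F\subset E_f$ with dense union. Let $K_F$ be the product of the special unitary groups of the simple summands of $F$.

Let $P_F^N$ be the projection onto the $K_F$-isotypic components whose types occur in $\bigoplus_{r\le N}u^{\otimes r}$. These projections decrease as $F$ grows. Their limit $P^N$ commutes with every $K_F$, with the centre of $G_f$, and with $G_d\times G_t$. It therefore commutes with $G(E)$.

We show that $P^N\neq0$ for some $N$. Fix a unit vector $\xi$. Choose conjugation-invariant identity neighbourhoods $O_k\subset SU(k)$, $k\le n$, so small that $\|\pi(g)\xi-\xi\|\le1/4$ whenever all components of $g\in K_F$ lie in them. This choice does not depend on $F$.

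Averaging over $O_k$ acts by a scalar on each irreducible representation of $SU(k)$. The scalar has modulus less than $1$ for a nontrivial representation, and it tends to zero at infinity in the dual. If a product of such scalars has modulus above $1/2$, then the number of nontrivial factors is bounded and their types lie in a fixed finite set.

Hence, for some $N$ independent of $F$, the product average over the $O_k$ has norm at most $1/2$ on the range of $1-P_F^N$. This gives $3/4\le\|P_F^N\xi\|+1/2$ for all $F$, so $P^N\ne0$. Restrict to its range.

**Step 3: the summand $E_d$.** If $E_d\ne0$, apply Propositions 5.1 and 6.1 with $G'=G_f\times G_t$. The properties obtained in Steps 1 and 2 persist in $\pi'$.

So we may assume that $G_d$ acts by $\chi\cdot(\sigma\circ\Gamma_{p,q})$, and that $G_f\times G_t$ commutes with $\chi$ and $\sigma$. If $E_d=0$, take $p=q=0$ and $\chi=1$. We now embed the whole of this representation in a sum of standard ones.

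**Step 4: the summand $E_f$.** Put $T=\bigoplus_{r\le N}E_f^{\otimes r}$ and $\Gamma(u)=\bigoplus_{r\le N}u^{\otimes r}$. Let $C\subset T$ be the closed span of $\bigcup_F\Gamma(K_F)$. It is a directed limit of finite-dimensional C\*-algebras. By Step 2, $\Gamma(u)\mapsto\pi(u)$ extends to a representation of $C$.

Let $\mathcal N$ be the commutant of this representation. Since $C$ is nuclear, we get a representation of the subalgebra $C\otimes_{\min}\mathcal N$ of $T\otimes_{\min}\mathcal N$. Extend it to a representation $\Sigma$ of the larger algebra on a space $H'\supset H$. We may assume $H'=\overline{\Sigma(T\otimes1)H}$. Then $x\mapsto x'=\Sigma(1\otimes x)$ is strongly continuous on bounded subsets of $\mathcal N$.

Let $\delta:G_f\to Z(E_f)_{sa}$ integrate the centre-valued trace. For $g=(g_d,g_f,g_t)$, put
$$\chi'(g)=\big(\chi(g_d)\,\pi(\exp i\delta(g_f))\,\pi(g_t)\big)'\;\Sigma\big(\Gamma(e^{-i\delta(g_f)})\otimes1\big).$$
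This is an abelian representation. It commutes with $\sigma(\cdot)'$ and with $\Sigma(T\otimes1)$. Hence
$$g\longmapsto\chi'(g)\;\sigma(\Gamma_{p,q}(u_{g_d}))'\;\Sigma(\Gamma(u_{g_f})\otimes1)$$
is a direct sum of standard representations of degrees $(p+r,q)$, $r\le N$.

On $H$ it agrees with $\pi$ on $G_d$, on $G_t$, on every $K_F$, and on $\exp iZ(E_f)_{sa}$. These generate a dense subgroup, so the proof is complete. ∎

## 8. Proofs of the consequences

A representation $\sigma$ of $T_{p,q}(A)$ is given by commuting linear or conjugate-linear \*-representations $\sigma_l$ of $A$. These extend normally to $A^{**}$. So
$$\sigma\Gamma_{p,q}(a)=\prod_l\sigma_l(a)$$
is defined and σ-strongly continuous on the unit ball of $A^{**}$. By Kaplansky's density theorem, $U_0(A)$ is σ-strongly dense in $U(A^{**})$.

We also note that abelian representations of $U_0(A)$ are invariant under conjugation by any $v\in U(A)$, because $vhv^*-h\in A_0$.

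### Proof of Theorem B

**The group $U_0(A)$.** Replacing $\pi$ by a quasi-equivalent representation, we may assume that it is contained in a standard representation on $H'$. We may also assume that $H$ generates $H'$ under $\chi$ and $\sigma$.

Let $T_h$ be the generator of $\chi(\exp ith)$. If the spectral projection $1_{[t,t+1]}(T_h)$ is nonzero, it is a nonzero intertwiner on $H$. Since $\pi$ is a factor representation, the whole spectrum of $\rho(h)$ then lies within $1+(p+q)\|h\|$ of $t$. So each $T_h$ is bounded. By the closed graph theorem $h\mapsto T_h$ is bounded, and $\chi$ is norm continuous.

Write $C^*(\chi(G))=C(Y)$. The points of $Y$ are continuous homomorphisms $G\to\mathbb T$. Then $\pi$ is a factor representation of the subalgebra $\mathcal C\subset C(Y,T_{p,q}(A))$ generated by the functions $y\mapsto y(u)\Gamma_{p,q}(u)$.

For open $O\subset Y$, let $I_O\subset\mathcal C$ be the ideal of functions vanishing on $O$. The ideal $\ker\pi$ is prime, so every finite open cover has a member $O$ with $I_O\subset\ker\pi$. By compactness, there is a point $y$ all of whose open neighbourhoods have this property. Thus $\|\pi(c)\|\le\|c(y)\|$ for all $c\in\mathcal C$.

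It follows that $\pi_1=\bar y\pi$ is a representation of the subalgebra $C^*(\Gamma_{p,q}(G))\subset T_{p,q}(A)$. This property is invariant under quasi-equivalence. Extending $\pi_1$ to $T_{p,q}(A)$ on a larger space proves the assertion.

**The group $U(A)$.** Embed $\pi|_{U_0(A)}$ in a direct sum $\pi'$ of standard representations, with abelian part $\chi$ and tensor part $\Phi$. For $v\in U(A)$, the unitary $\Phi(v)$ implements conjugation by $v$ on $\pi'(U_0(A))$.

Moreover, $\Phi(v)$ is a strong limit of unitaries $\chi(u)^{-1}\pi'(u)$ with $u\in U_0(A)$. These commute with the centre of $\pi'(U_0(A))''$. Restriction to $H$ maps that centre onto the centre of $\pi(U_0(A))''$. The latter therefore commutes with $\pi(U(A))$, so $\pi|_{U_0(A)}$ is a factor representation.

Write $\pi|_{U_0(A)}=y\pi_1$ as above. By density, $\pi_1$ extends to $U(A)$ as a subrepresentation of $\sigma\circ\Gamma_{p,q}$, with values in $\pi(U_0(A))''$. The operators $\gamma(v)=\pi_1(v)^{-1}\pi(v)$ commute with this algebra. So $\gamma$ is a representation commuting with $\pi_1$, and it equals $y$ on $U_0(A)$. The centre of $\gamma(G)''$ is central in $\pi(G)''$, hence scalar. ∎

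### Proof of Theorem C

We use the following estimate from [EI, §3.2]. Let $\alpha,\beta$ be partitions, and let $\chi_{\alpha,\beta}$ be the normalized irreducible character of $U(k)$ whose signature has positive part $\alpha$ and negative part $\beta$. With $\operatorname{tr}$ the normalized trace,
$$\big|\chi_{\alpha,\beta}(u)-\operatorname{tr}(u)^{|\alpha|}\,\overline{\operatorname{tr}(u)}^{\,|\beta|}\big|\le C_{\alpha,\beta}/k. \tag{9}$$

**Lemma 8.1.** *Let $M$ be a von Neumann algebra with no finite type I summand, and let $T(M)$ be its compact space of tracial states. Suppose a character $\varphi$ of $U(M)$ is a diagonal matrix coefficient of $\sigma\circ\Gamma_{p,q}$, with all $\sigma_l$ normal. Then $\varphi=\int\varphi_x\,d\mu(x)$ for a probability measure $\mu$ on*
$$\Omega=\bigsqcup_{p'\le p,\ q'\le q}T(M)^{p'}\times T(M)^{q'},$$
*where $\varphi_x=\prod_i\tau_i\prod_j\overline{\tau'_j}$ for $x=((\tau_i),(\tau'_j))$.*

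*Proof.* The properly infinite summand of $M$, if nonzero, contains $B(\ell^2)$ unitally. Take a projection $e\in B(\ell^2)$ of infinite rank and corank. A unitary supported in the corner of $e$, or of its complement, has conjugates tending strongly to $1$. So it lies in the closed normal subgroup $\{\varphi=1\}$. The two corners generate the summand as a Lie ideal, so $\varphi$ is trivial on that summand. We may thus assume that $M$ is of type II₁.

Fix $R\subset M$. Consider the algebras $F=M_k\otimes Z_0$, with $M_k\subset R$ and $Z_0$ a finite-dimensional unital subalgebra of the centre. On $U(F)$, $\varphi$ is a convex combination of products of characters $\chi_{\alpha_i,\beta_i}$, with $\sum|\alpha_i|\le p$ and $\sum|\beta_i|\le q$.

By (9), $\varphi|_{U(F)}$ is within $C_{p,q}/k$ of $\int\varphi_x\,d\mu_F$ for some probability measure $\mu_F$ on $\Omega$. A weak\* cluster point $\mu$ gives the formula on $\bigcup_FU(F)$, and hence on all conjugates of these unitaries.

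By spectral approximation and comparison of projections, every $u\in U(M)$ admits such conjugates $u_n$ for which the centre-valued trace of $|u_n-u|^2$ tends to zero in norm. Both sides of the formula pass to this limit. ∎

Let $\varphi$ be an extreme character of $G$, and apply Theorem B to its finite factor representation. A trace is multiplicative on products from two commuting subfactors. So $\varphi=\psi\varphi_1$, where $\psi$ and $\varphi_1$ are the extreme characters of $\gamma$ and $\pi_1$. The character $\psi$ factors through $G/\overline{[G,U_0(A)]}$.

By density, $\varphi_1$ extends to a character of $U(A^{**})$, to which Lemma 8.1 applies. By extremality, $\varphi_1$ equals on $G$ the average of $\varphi_x$ over any set of positive measure. Shrinking such sets to a point $x\in\operatorname{supp}\mu$ gives $\varphi_1=\varphi_x$.

The traces occurring in $x$ restrict to extreme traces of $A$. Otherwise, decomposing one of them would decompose $\varphi_1$ into two characters that differ near the identity.

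Conversely, let $\varphi_1$ be a product of extreme traces and their conjugates. Let $M$ be the direct sum of the II₁ factors associated with the distinct traces involved. By Lemma 8.1, any character of $U(M)$ dominated by a multiple of $\varphi_1$ is a convex combination of monomials in these traces and their conjugates. These monomials are linearly independent, so $\varphi_1$ is extreme on $U(M)$.

The image of $U_0(A)$ is strongly dense in $U(M)$. So the GNS representation $\pi_1$ of $\varphi_1$ generates the same factor on $U_0(A)$, on $G$ and on $U(M)$. The factor representation $\gamma$ associated with $\psi$ is scalar on $U_0(A)$. Hence $\gamma\otimes\pi_1$ generates the factor $\gamma(G)''\,\bar\otimes\,\pi_1(G)''$, and $\psi\varphi_1$ is extreme. ∎

### Proof of Theorem D

Since $A$ has no tracial state, abelian representations are trivial and $A^{**}$ is properly infinite.

**Part 1.** We claim that a nondegenerate representation of $\mathcal S(A)$ and the corresponding representation of $U_0(A)$ generate the same von Neumann algebra. By passing to a larger space, we may assume that it is the restriction of a family of representations $\sigma_{p,q}$ of the algebras $T_{p,q}(A)$.

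Put $\Phi(a)=\bigoplus_{p,q}\sigma_{p,q}\Gamma_{p,q}(a)$ for contractions $a\in A^{**}$, and let $\mathcal M=\Phi(U_0(A))''$. The map $\Phi$ is multiplicative, \*-preserving and σ-strongly continuous.

Choose a unital copy of $B(\ell^2)$ in $A^{**}$ and an isometry $v\in B(\ell^2)$ of infinite corank. It is a strong limit of unitaries. By the $2\times2$ unitary dilation, every contraction in $A^{**}$ has the form $v^*uv$ with $u$ unitary. Hence $\Phi(a)\in\mathcal M$ for every contraction $a$.

The operators $\Phi(z1)=\bigoplus z^p\bar z^q$, $|z|\le1$, separate the summands. By polarization, the elements $\Gamma_{p,q}(a)$, $a\in A$, span a dense subspace of $T_{p,q}(A)^{S_p\times S_q}$. This proves the claim.

Applied to direct sums, the claim shows that the functor is fully faithful. It also shows that the image is closed under subrepresentations. Theorem A then gives essential surjectivity.

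**Part 2.** A state invariant under conjugation by $U_0(A)$ is tracial. By weak\* compactness, there are a finite set $F\subset U_0(A)$ and $\varepsilon>0$ such that every state $\omega$ satisfies
$$\max_{u\in F}\|\omega\circ\operatorname{Ad}u-\omega\|\ge2\varepsilon .$$

Let $\pi$ have no nonzero invariant vector. By Theorem A, it embeds in a direct sum $\pi'$ of representations $\sigma\circ\Gamma_{p,q}$ with $p+q>0$. Taking the first tensor factor in each summand gives a real-linear unital \*-representation $\theta$ of $A$ with
$$\pi'(u)\theta(a)\pi'(u)^*=\theta(uau^*).$$
A unit vector $\xi$ defines a state by $\omega(a)=\langle\theta(a)\xi,\xi\rangle$ for $a\in A_{sa}$. This state satisfies $\|\omega\circ\operatorname{Ad}u-\omega\|\le2\|\pi(u)\xi-\xi\|$. So $(F,\varepsilon)$ is a Kazhdan pair. ∎

### Proof of Theorem E

Apply Propositions 5.1 and 6.1 with $E=M$, and use Zorn's lemma. It remains to check that, in the proof of Proposition 6.1, $\chi_0$ is trivial and the $\sigma_l$ are normal. Both $\chi_0$ and the $\pi_l$ are now σ-strongly continuous representations of $U(D)$.

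On the properly infinite summand of $D$ there are no traces, so $\chi_0$ is trivial there. In the II₁ summand, split a projection $e$ into $n$ equivalent projections, one of which is $e_n$. Then
$$\chi_0(e^{ite})=\chi_0(e^{inte_n})\to1,$$
since $e_n\to0$ strongly. Thus $\chi_0=1$.

By (7), each $\sigma_l$ is σ-strongly continuous on unitaries. Applying this to the unitaries $1-2e$ shows that $\sigma_l$ is completely additive on projections, hence normal. ∎
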